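\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\defi}[1]{\textbf{\emph{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\eps}{\varepsilon}

\title{History-Independent Load Balancing with Constant Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two-choice load balancing can be made (strongly) history independent with $O(1)$ expected recourse per insertion or deletion. With $n$ bins and a current set $S$ of balls, our algorithm has maximum load $|S|/n+O(1)$ with high probability, and it has maximum load at most $\lceil |S|/n\rceil+1$ whenever any allocation does. This improves the $O(\log\log(m/n))$ recourse that Bender, Kuszmaul, Shi, and Silver obtained for sets of up to $m$ balls, and it disproves their conjecture that this bound is optimal. When $m$ is known and $m/n\to\infty$, we achieve maximum load $\lceil m/n+o(1)\rceil$ with expected recourse $3+o(1)$, counting the inserted or deleted ball itself.
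\end{abstract}

\section{Introduction}\label{sec:intro}

A data structure is (strongly) \defi{history independent} \cite{Mic,NT} if snapshots of its state tell an observer what it contained when they were taken, and nothing more. For problems like the one studied here, this amounts to requiring that the state be a function of the current contents and of random bits fixed in advance \cite{HHMPR}. Such a data structure cannot postpone work: after every operation it must move to the one state prescribed for its new contents. This paper shows that, for two-choice load balancing, a constant expected number of moves is enough.

\paragraph{Two-choice load balancing.} There are $n$ bins and a changing set $S$ of at most $m$ balls. Every ball $x$ has to be kept in one of two independent, uniformly random bins $h_1(x),h_2(x)$. Write $\mu=m/n$. An algorithm is judged by its \defi{overload}, which is the maximum load minus $\mu$, and by its \defi{recourse}, which is the number of balls it moves in one insertion or deletion.

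\paragraph{Past work: Static and history-dependent solutions.} For a static set, Sanders, Egner, and Korst \cite{SEK} proved that maximum load $\lceil\mu\rceil+1$ is achievable with high probability. The exact density up to which a fixed load $K$ is achievable was determined in \cite{CSW,FR}. For insertions alone, the greedy rule has overload $O(\log\log n)$ and never relocates a ball \cite{ABKU,BCSV}, but deletions destroy this guarantee \cite{BK}. Bucketized cuckoo hashing \cite{DW} supports both operations with constant overload and expected recourse $O(\mu)$; see the discussion in \cite{BKSS}.

\paragraph{Past work: History-independent solutions.} Naor, Segev, and Wieder \cite{NSW} obtained constant overload and constant expected recourse for $\mu\le 1/2-\Omega(1)$. For general $\mu$, the best result we know of, with or without history independence, is due to Bender, Kuszmaul, Shi, and Silver \cite{BKSS}. Their algorithm has overload $O(1)$ with high probability and expected recourse $O(\log\log\mu)$. They conjectured that constant overload forces recourse $\Omega(\log\log\mu)$. They also asked for any superconstant lower bound, and whether history-dependent algorithms can do better.

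More recently, Krapivin and Kuszmaul \cite{KK} introduced braided cuckoo hashing, whose basic version is history independent. It supports load factor $1-\eps$ with $O(\log\eps^{-1})$-time operations. It relies on a specially designed pair of correlated, nonuniform hash functions, so it does not apply when the two choices are independent and uniform.

\subsection{This Paper: Constant Overload with Constant Recourse}

We give a history-independent algorithm whose overload and expected recourse are both bounded by constants, for all $m$ and $n$. Thus the conjecture of \cite{BKSS} is false, and no superconstant lower bound exists. The construction has three steps.

\paragraph{Warmup: A history-independent auction.} In Section~\ref{sec:auction}, each ball makes increasing bids on its two bins in alternation, and each bin holds its $K$ highest bids. For fixed $K$, this works at every density below the static threshold $\lambda_K^*$ for load $K$.

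\begin{thm}\label{thm:threshold}
Fix an integer $K\ge2$ and a constant $\lambda<\lambda^*_K$. For $m\le\lambda n$, there is a history-independent two-choice algorithm with expected recourse $O_{K,\lambda}(1)$ under which each set has maximum load at most $K$ with probability $1-O_{K,\lambda}(n^{1-K})$.
\end{thm}

\paragraph{A better algorithm for large loads: Slice, Spread, and Drain.} The algorithm of \cite{BKSS} performs $\Theta(\log\log\mu)$ rounds of smoothing, and each round contributes to the recourse. In Section~\ref{sec:drain}, we perform just one such round. We then send the remaining surplus to a small set of bins, where the fluctuations of many bins largely cancel. The auction repairs the rare failures.

\begin{thm}\label{thm:heavy}
Let $\mu=m/n$ be at least a sufficiently large constant. There is a history-independent two-choice algorithm with expected recourse at most $3+O(\mu^{-4/5})$ under which each set has maximum load at most $\lceil\mu+2\mu^{-1/5}\rceil$ with probability at least $1-n^{-\mu^{0.01}}$.
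\end{thm}

This load bound equals the trivial optimum $\lceil\mu\rceil$ unless $\lceil\mu\rceil-\mu<2\mu^{-1/5}$. Appendix~\ref{app:lower} shows that the constant $3$ cannot be lowered below $2$ by any algorithm that ignores the hashes of absent balls.

Section~\ref{sec:final} combines the two algorithms and removes the need to know $m$. Let $\OPT(S)$ be the smallest maximum load of any allocation of $S$ that respects the hashes. The main result is the following.

\begin{thm}\label{thm:main}
For every $n$, there is a history-independent two-choice algorithm, defined on all finite sets of balls, whose expected recourse is at most an absolute constant. On every set $S$, its maximum load is always at most
\[
\max\bigl\{\lceil |S|/n\rceil+1,\ \OPT(S)\bigr\}.
\]
For each fixed integer $c\ge1$, its maximum load is at most $\lceil |S|/n\rceil+c$ with probability $1-O(n^{-c})$.
\end{thm}

These theorems concern the number of balls moved. We make no claim about update time, and we have not tried to make the hidden constants small.

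\paragraph{Where the ideas come from.} Slicing and spreading is due to \cite{BKSS}. Keeping the free space in a small part of the table is a feature of filter hashing \cite{FPSS} and braided cuckoo hashing \cite{KK}. The auction is a form of deferred acceptance \cite{GS} with the priority rule of Robin Hood hashing \cite{CLM}. Priorities and stable matchings were used for history-independent hashing by Naor and Teague \cite{NT} and by Blelloch and Golovin \cite{BG}. Bounding total work by a sum of labels appears in \cite{KA}, and randomized size thresholds are a standard tool for history-independent resizing \cite{HHMPR}. Our contributions are a two-move scheme that confines the free space under uniform hashing, and a way to embed that scheme in a monotone process whose repairs are cheap.

\section{Preliminaries}\label{sec:prelim}

\paragraph{The model.} We use the model of \cite{BKSS}. Balls belong to a universe with a fixed \defi{canonical order}. The functions $h_1,h_2$ from the universe to $[n]$ are independent and fully random, and the algorithm has an independent random tape. We assume $n\ge2$, since $n=1$ is trivial.

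A history-independent algorithm maps $S$, the hash functions, and the tape to an allocation $\mathcal A_S$ with $\mathcal A_S(x)\in\{h_1(x),h_2(x)\}$. For $S'=S\cup\{z\}$, the recourse of passing between $S$ and $S'$, in either direction, is
\[
1+|\{x\in S:\mathcal A_S(x)\ne\mathcal A_{S'}(x)\}|.
\]
The \defi{expected recourse} is the supremum of the expectation of this quantity over fixed pairs $S,S'$.

\paragraph{Graph notation.} For a set of balls that is clear from context, $e(U)$ counts the balls with both choices in $U\subseteq[n]$, and $\deg(v)$ counts the balls that have $v$ as a choice. By Hall's theorem, $\OPT\le K$ if and only if $e(U)\le K|U|$ for all $U$. We write $a^+=\max(a,0)$. The concentration bounds we use are stated in Appendix~\ref{app:conc}.

\paragraph{The static threshold.} Let $\lambda_K^*\le K$ be the supremum of all $\lambda$ such that $\lfloor\lambda n\rfloor$ balls have $\OPT\le K$ with probability tending to $1$ as $n\to\infty$. The next lemma is close to known static results \cite{SEK,CSW,FR}. Appendix~\ref{app:density} proves it in the form we need.

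\begin{lemma}\label{lem:density}
Fix an integer $K\ge2$.
\begin{enumerate}
\item[(a)] For each $\lambda<\lambda^*_K$ there is a $\gamma>0$ such that any fixed set of at most $\lambda n$ balls satisfies, with probability $1-O_{K,\lambda}(n^{1-K})$, that $e(U)\le(1-\gamma)K|U|$ for all $U\subseteq[n]$.
\item[(b)] $\lambda^*_K>K-1$.
\end{enumerate}
\end{lemma}

\section{The History-Independent Auction}\label{sec:auction}

We describe the auction in enough generality to reuse it in Section~\ref{sec:drain}. An \defi{auction} with capacity $K$ on a finite set $T$ of balls is specified by:
\begin{itemize}
\item a labeling of each ball's two choices as its \defi{home} and its \defi{alternate};
\item a total order on balls;
\item an \defi{opening level} $s_T(x)\in\{0,1\}$ for each $x\in T$.
\end{itemize}
All three may depend on the hashes, but only the opening levels may depend on $T$.

\paragraph{Bids.} A \defi{bid} is a pair $(x,j)$, where the integer $j\ge0$ is its \defi{level}. It goes to the home of $x$ if $j$ is even, and to the alternate if $j$ is odd. Bids are ranked by level, with ties broken by the order on balls. Within a set $B$ of bids, a bid is \defi{rejected} if at least $K$ higher bids of $B$ go to the same bin, and it is \defi{held} otherwise. The set $B$ is \defi{closed} if it contains the successor $(x,j+1)$ of each of its rejected bids $(x,j)$.

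A rejected bid stays rejected when bids are added. Hence intersections of closed sets are closed, and there is a unique smallest closed set $B(T)$ containing the \defi{opening bids} $(x,s_T(x))$, $x\in T$.

We can construct $B(T)$ by a \defi{run}. Start with the opening bids. Repeatedly pick a ball whose latest bid is rejected and add its next bid, never making such a ball wait forever. The finite sets that arise are the \defi{stages} of the run. Every stage lies in $B(T)$, and the union of the stages is closed, so this union is $B(T)$. In every stage, only the latest bid of a ball can be held. In particular, \emph{the held bids belong to distinct balls}.

Let $c_T(x)\le\infty$ be the supremum of the levels of the bids of $x$ in $B(T)$, and define the \defi{total level}
\[
\Psi(T)=\sum_{x\in T}c_T(x).
\]
If $\Psi(T)<\infty$, then each ball has exactly one held bid in $B(T)$. These bids allocate $T$ with maximum load at most $K$.

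\paragraph{The allocation algorithm.} The algorithm has an integer \defi{window} $W\ge1$. Its tape supplies a uniformly random $J\in\{0,\dots,W-1\}$, together with independent uniform hashes for dummy balls $d_1,d_2,\dots$, which we append to the canonical order. Given $S$, it forms $T=S\cup\{d_1,\dots,d_J\}$. If $\Psi(T)<\infty$, it puts each $x\in S$ in the bin that holds its bid. Otherwise, it uses the lexicographically first allocation of $S$ with maximum load $\OPT(S)$.\footnote{The second case can be recognized, because it occurs exactly when $\OPT(T)>K$. Indeed, in an infinite run, let $U$ be the set of choices of the balls that bid forever. Eventually these balls own all $K|U|$ held bids in $U$ while one more of them is rejected, so $e(U)>K|U|$.} The algorithm is history independent by construction, and it always satisfies
\begin{equation}\label{eq:load}
\text{maximum load}\le\max\{K,\OPT(S)\}.
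\end{equation}

The analysis rests on two lemmas. The first says that the number of bids decays geometrically with the level, provided that the rejecting bins span a sparse graph.

\begin{lemma}\label{lem:decay}
Let $Z$ contain every bin that rejects a bid of level at least $1$ in $B(T)$. Suppose that $0<\gamma\le 1$ and $e(U)\le(1-\gamma)K|U|$ for all $U\subseteq Z$. Then $B(T)$ has at most $2K|Z|/\gamma$ bids of level at least $3$. Consequently, $\Psi(T)\le2|T|+2K|Z|/\gamma$.
\end{lemma}
\begin{proof}
It suffices to bound the number of such bids in an arbitrary stage. For $j\ge1$, let $N_j$ be the number of balls whose latest bid has level at least $j$. This is also the number of bids of level $j$. Let $V_j\subseteq Z$ be the set of bins that reject a bid of level at least $j$ in this stage.

Each bin of $V_j$ holds $K$ bids of level at least $j$. Held bids belong to distinct balls, so $K|V_j|\le N_j$. A ball counted by $N_{j+2}$ has had its bids of levels $j$ and $j+1$ rejected, so both of its choices are in $V_j$. Therefore
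\[
N_{j+2}\le e(V_j)\le(1-\gamma)K|V_j|\le(1-\gamma)N_j .
\]
The same chain gives $N_3,N_4\le K|Z|$. Summing two geometric series yields $\sum_{j\ge3}N_j\le2K|Z|/\gamma$.
\end{proof}

Call an auction \defi{monotone} if adding a ball to $T$ never decreases any $c_T(x)$. Call it \defi{symmetric} if the distribution of $\Psi(T)$ depends only on $|T|$. Both auctions in this paper are symmetric, since they use a ball's identity only through its hashes and the canonical order. The second lemma turns a bound on the total level into a bound for a single operation.

\begin{lemma}\label{lem:window}
Consider a monotone symmetric auction and a number $M>0$. Let $T_N$ denote a fixed set of $N$ balls, and put $f(N)=\E[\min(\Psi(T_N),M)]$. If $|S|=k$, then the expected recourse between $S$ and $S\cup\{z\}$ is at most
\[
1+\frac{f(k+W)-f(k)}{W}+k\Pr[\Psi(T_{k+W})>M].
\]
\end{lemma}
\begin{proof}
Condition on $J=j$, and let $T$ and $T'=T\cup\{z\}$ be the two padded sets. Suppose that $\Psi(T')\le M$. Then both auctions terminate, no level decreases from $T$ to $T'$, and every ball that changes bins increases its level. So at most $\Psi(T')-\Psi(T)$ balls of $S$ change bins. In all cases, the number that change bins is therefore at most
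\[
\min(\Psi(T'),M)-\min(\Psi(T),M)+k\cdot\mathbf 1[\Psi(T')>M].
\]
By symmetry and monotonicity, the expectation of this is at most $f(k+j+1)-f(k+j)+k\Pr[\Psi(T_{k+W})>M]$. The average over $j$ telescopes.
\end{proof}

In the \defi{plain auction}, the home of $x$ is $h_1(x)$, the order is canonical, and all opening levels are $0$. It is monotone because $B(T\cup\{z\})$ is a closed set containing the opening bids of $T$.

\begin{prop}\label{prop:plain}
Fix $K\ge2$ and $\lambda<\lambda_K^*$. If $|S|+W\le\lambda n$, then the plain auction has expected recourse $O_{K,\lambda}(1+n/W)$ between $S$ and $S\cup\{z\}$.
\end{prop}
\begin{proof}
Take $\gamma$ from Lemma~\ref{lem:density}(a), and let $M=2Kn+2Kn/\gamma$. By Lemma~\ref{lem:decay} with $Z=[n]$, we have $\Pr[\Psi(T_{|S|+W})>M]=O(1/n)$. Lemma~\ref{lem:window} bounds the expected recourse by $1+M/W+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
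Choose $\lambda'\in(\lambda,\lambda_K^*)$ and $W=\lceil(\lambda'-\lambda)n\rceil$. If $|S|\le m-1$, then $|S|+W\le\lambda'n$, so Proposition~\ref{prop:plain} bounds the recourse. The load bound follows from \eqref{eq:load}, Lemma~\ref{lem:density}(a), and Hall's theorem.
\end{proof}

\section{Improving the Recourse: Slicing, Spreading, and Draining}\label{sec:drain}

The constant in Proposition~\ref{prop:plain} depends on $K$. In this section, we design an auction, \defi{Slice, Spread, and Drain}, that has no such dependence.

Throughout the section, $K$ is an integer that is at least a sufficiently large absolute constant $K_0$, and $\eps=K^{-0.2}$. The auction also takes a real \defi{scale} $L\in[K,2K]$. The freedom to choose $L\ne K$ is needed only in Section~\ref{sec:final}. All implicit constants in this section are absolute.

\begin{prop}\label{prop:drain}
If $|S|+W\le(K-\eps)n$, then Slice, Spread, and Drain has expected recourse at most $3+(1+n/W)/K$ between $S$ and $S\cup\{z\}$.
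\end{prop}

\subsection{Slice, Spread, and Drain Overview}

For this overview, suppose that $n$ is much larger than $K$ and that there are $(K-\eps)n$ balls.

\paragraph{Sinks.} We designate a $K^{-0.72}$ fraction of the bins as sinks, and call the others regular. A ball with one choice of each kind starts in its regular bin. A regular bin then has about $2K^{0.28}$ balls that it could send to sinks, and its average surplus over $K$ is about $K^{0.28}$. Its load fluctuates by about $K^{0.5}$, however, which is too much for these balls to correct.

\paragraph{Two moves.} One slice-and-spread round among the regular bins reduces the fluctuations to about $K^{0.26}$. Almost every regular bin can now drain balls to sinks until its load is exactly $K$. This pushes nearly all of the $\eps n$ free slots into the sinks, about $K^{0.52}$ per sink. The load of a sink fluctuates by only about $K^{0.5}$, so the sinks need no further balancing. An insertion adds at most one to the number of spread balls, and at most one to the number of drained balls.

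\paragraph{Failures.} A fraction $\exp(-K^{\Omega(1)})$ of the bins may still overflow. We arrange for the two moves to be the first steps of a monotone auction, and we let the auction continue. By Lemma~\ref{lem:window}, we then only need to bound the \emph{total} number of additional bids. We never need to trace how one insertion affects the repairs.

\subsection{Slice, Spread, and Drain Full Description}

\paragraph{Parameters.} Let
\[
H=\lceil n/L^{0.72}\rceil,\qquad \delta=H/n,\qquad \Delta=\delta K,\qquad \tau=\lfloor(1-\delta)K-K^{0.52}\rfloor .
\]
Bins $1,\dots,H$ are \defi{sinks}, and the other $n'=(1-\delta)n$ bins are \defi{regular}. Note that
\begin{equation}\label{eq:params}
\delta\le1/2,\qquad \Delta\ge K^{0.28}/2,\qquad\text{and}\qquad \delta\le2K^{-0.72}\ \text{ if }H\ge2 .
\end{equation}

\paragraph{The auction.} A ball has one of three \defi{types}. It is a \defi{bulk ball} if both of its choices are regular, a \defi{drain ball} if exactly one is, and a \defi{sink ball} if neither is.
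\begin{itemize}
\item The home of a drain ball is its regular choice. The home of any other ball $x$ is $h_1(x)$.
\item Drain balls are lower than all other balls. Apart from this, the order is canonical.
\item Among the bulk balls of $T$ with a given home, all but the $\tau$ highest are \defi{sliced}. Sliced balls open at level $1$, which spreads them to their alternates. All other balls open at level $0$.
\end{itemize}
This specifies the algorithm completely. The remaining definitions are for the analysis.

\paragraph{The plan.} The level-$0$ bid of a drain ball is \defi{soft}, and every other bid is \defi{firm}. Every firm bid outranks every soft bid. For a regular bin $v$, let $P_v$ and $D_v$ be its numbers of firm and soft opening bids. Among the opening bids, $v$ rejects exactly the lowest
\[
q_v=\min\{D_v,\,(P_v+D_v-K)^+\}
\]
of its soft bids. We call the corresponding balls \defi{drained}.

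The \defi{plan} consists of the opening bids and the level-$1$ bids of the drained balls. It is a stage of a run. For a sink $v$, let $P_v$ be its number of bids in the plan. Thus, for every bin, $P_v$ counts the firm planned bids, and $P_v\le\deg(v)$. The \defi{planned allocation} puts each ball in the bin of its latest planned bid.

Let $\Psi_0(T)$ be the number of sliced or drained balls, and let $\Phi(T)$ be the number of bids of $B(T)$ outside the plan. Then
\begin{equation}\label{eq:split}
\Psi(T)=\Psi_0(T)+\Phi(T).
\end{equation}

\begin{lemma}\label{lem:plan}
Adding a ball $z$ to $T$ increases $\Psi_0$ by at most $2$, and it changes the vector $(P_v)_{v\in[n]}$ by at most $2$ in $\ell_1$ norm. For regular $v$, it decreases neither $P_v$ nor $q_v$.
\end{lemma}
\begin{proof}
If $z$ is a sink ball, the only change is that $P_w$ increases by one at its home $w$.

If $z$ is a drain ball with home $v$, then $D_v$ increases by one and $q_v$ by zero or one. The set of drained balls stays the same, gains one ball, or exchanges one ball for $z$.

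If $z$ is a bulk ball, then either the number of unsliced bulk balls at its home grows by one and the sliced set is unchanged, or that number remains $\tau$ and the sliced set gains exactly one ball. Either way, $P_v$ increases by one at one regular bin $v$ and is unchanged at the others. So $q_v$ increases by zero or one, and the set of drained balls gains at most one ball.
\end{proof}

\subsection{The Loads in the Plan}

Let $r=2\lceil K^{0.1}\rceil$. We first show that a bin almost always has room for $r$ more firm bids. Call an event \defi{rare} if its probability is $\exp(-\Omega(K^{0.04}))$. Since $K\ge K_0$, such a bound absorbs any fixed polynomial factor in $K$.

\begin{lemma}\label{lem:margin}
Let $|T|\le(K-\eps)n$, and fix a bin $v$. The event $P_v>K$ is rare. If $H\ge2$, then the event $P_v>K-r$ is also rare.
\end{lemma}
\begin{proof}
Let $Y$ be the sum of $P_w$ over the sinks $w$. It equals the number of sink balls plus $\sum_u q_u$. Condition on the types of all balls and on all of their regular choices. This determines $Y$ and the set of drained balls, and it leaves the sink choices independent and uniform among the sinks. Thus
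\begin{equation}\label{eq:sinkbin}
\text{given $Y$, each sink $w$ has }P_w\sim\Bin(Y,1/H).
\end{equation}
By Lemma~\ref{lem:plan}, adding balls decreases neither $Y$ nor any regular bin's $P_v$. We may therefore assume that $N=|T|=\lfloor(K-\eps)n\rfloor$. Put $\lambda=N/n\in[K-1,K]$.

\emph{Slicing.} For regular $u$, let $A_u$ be the number of bulk balls with home $u$. It is binomial with mean $(1-\delta)\lambda\ge\tau+K^{0.52}-1$, so $A_u<\tau$ is rare. Since $(\tau-A_u)^+\le K$, Markov's inequality shows that $\sum_u(\tau-A_u)^+>n'$ is rare.

The total $A=\sum_uA_u$ has mean $n'(1-\delta)\lambda$. The variable $N-A$ is binomial with mean at most $2\delta N\le4n'\Delta$, so $|A-\E A|>n'\Delta/10$ is rare. The number of sliced balls is
\[
X=\sum_u(A_u-\tau)^+=A-n'\tau+\sum_u(\tau-A_u)^+ .
\]
Hence, outside a rare event,
\begin{equation}\label{eq:X}
\bigl|\tau+X/n'-(K-\Delta)\bigr|\le\Delta/10+1 .
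\end{equation}

\emph{Spreading.} Condition on types and homes for which \eqref{eq:X} holds. These determine the sliced balls, whose alternates remain independent and uniform among the regular bins. The number $X_v$ of sliced balls whose alternate is a given regular bin $v$ is thus binomial with mean $X/n'\le K^{0.52}+\Delta$. By \eqref{eq:params},
\[
\Pr\bigl[|X_v-X/n'|>\Delta/10\bigr]\le 2\exp\Bigl(-\Omega\Bigl(\frac{\Delta^2}{K^{0.52}+\Delta}\Bigr)\Bigr)=\exp(-\Omega(K^{0.04})).
\]
Now remove the conditioning. Since $P_v=\min(A_v,\tau)+X_v$, outside a rare event we have
\[
K-\tfrac54\Delta\le P_v\le K-\tfrac34\Delta\le K-r .
\]
This proves the lemma for regular bins.

\emph{Draining.} For regular $u$, the variable $D_u$ is binomial with mean $2\delta\lambda\ge2\Delta-1$, so $D_u<3\Delta/2$ is rare. Therefore $P_u+D_u<K$ is rare. By Markov's inequality, $\sum_u(K-P_u-D_u)^+\le\eps n/2$ outside a rare event. The planned allocation leaves $P_u+D_u-q_u\ge\min(K,P_u+D_u)$ balls in $u$. So, outside a rare event,
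\[
Y\le N-n'K+\eps n/2\le HK-\eps n/2 .
\]
If $H=1$, this gives $P_w=Y\le K$ for the unique sink $w$. If $H\ge2$, it gives $Y/H\le K-\eps/(2\delta)\le K-K^{0.52}/4$ by \eqref{eq:params}. Then \eqref{eq:sinkbin} and a Chernoff bound show that $P_w>K-r$ is rare.
\end{proof}

\subsection{Bounding the Unplanned Bids}

The goal of this subsection is to show that the auction departs very little from the plan.

\begin{prop}\label{prop:unplanned}
Let $|T|\le(K-\eps)n$ and $M=6Kn$. Then
\[
\Pr[\Psi(T)>M]\le n^{-K^{0.01}}\qquad\text{and}\qquad\E[\min(\Phi(T),M)]\le n/K .
\]
In particular, $\Pr[\OPT(T)>K]\le n^{-K^{0.01}}$.
\end{prop}

Define the \defi{crowding} of the plan to be the integer
\[
G=\sum_{v\in[n]}(P_v-K+r)^+ .
\]
Say that a bin \defi{overflows} when it receives its $(K+1)$st firm bid. Only a bin that has overflowed can reject a firm bid. Let $Z$ be the set of bins that overflow in $B(T)$. The next lemma is deterministic, and it shows that overflows cannot spread far in a locally sparse graph.

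\begin{lemma}\label{lem:repair}
Suppose that $|T|\le Kn$, and that $e(U)\le r|U|/2$ whenever $|U|\le4G$. Then
\[
|Z|\le4G,\qquad\Psi(T)\le6Kn,\qquad\Phi(T)\le\sum_{v\in Z}\bigl(4\deg(v)+8K\bigr).
\]
\end{lemma}
\begin{proof}
Fix a run that passes through the plan. Let $Z_1$ consist of the bins with $P_v>K-r$, together with the sinks in $Z$.

\emph{Step 1: $|Z_1|\le2G$.} At most $G$ bins have $P_v>K-r$. In the plan, the soft bid of every undrained drain ball is held, and each bin $v$ rejects $(P_v-K)^+$ firm bids. The plan therefore has $|T|-\sum_v(P_v-K)^+\ge|T|-G$ held bids. During the run, the number of bids held by a bin never decreases, and the total never exceeds $|T|$. A sink in $Z$ with $P_v\le K-r$ increases its number of held bids from $P_v$ to $K$. So there are at most $G$ such sinks.

\emph{Step 2: $|Z\setminus Z_1|\le2G$.} Let $v\in Z\setminus Z_1$. Then $v$ is regular and $P_v\le K-r$. Consider its first $K+1$ firm bids. They belong to distinct balls, since $v$ rejects no firm bid before it overflows. More than $r$ of them are unplanned, and each of those is the successor of a bid that was rejected at the ball's other choice. That rejected bid was firm, because the successor of a soft bid goes to a sink. Thus more than $r$ balls join $v$ to bins that overflowed before $v$.

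If $G=0$, then $Z_1$ is empty and no bin can be the first to overflow, so $Z$ is empty. Suppose that $G\ge1$ and $|Z\setminus Z_1|>2G$. Let $U$ consist of $Z_1$ and the first $2G$ bins outside $Z_1$ to overflow. Then $|U|\le4G$ and $e(U)>2Gr\ge r|U|/2$, a contradiction. We conclude that $|Z|\le4G$.

\emph{Step 3: Counting bids.} All bids of level at least $1$ are firm, and $r\le K$. So Lemma~\ref{lem:decay} applies to $Z$ with $\gamma=1/2$. There are at most $4K|Z|$ bids of level at least $3$, and $\Psi(T)\le2|T|+4K|Z|\le6Kn$.

Write $\Phi(T)=\Phi_{\rm firm}+\Phi_{\rm soft}$, according to whether an unplanned bid is the successor of a firm bid or of a soft bid. A ball with a rejected firm bid has a choice in $Z$, and it has at most two unplanned bids of level less than $3$. Hence
\[
\Phi_{\rm firm}\le2\sum_{v\in Z}\deg(v)+4K|Z| .
\]
If a regular bin $v$ receives $b_v$ unplanned bids, then the number of soft bids it rejects is
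\[
\min\{D_v,(P_v+D_v+b_v-K)^+\}\le q_v+b_v .
\]
Thus $\Phi_{\rm soft}\le\sum_vb_v$. Every unplanned bid to a regular bin is the successor of a firm bid, so $\sum_vb_v\le\Phi_{\rm firm}$. Therefore $\Phi(T)\le2\Phi_{\rm firm}$, as required.
\end{proof}

We next check that the graph is locally sparse.

\begin{lemma}\label{lem:sparse}
Let $|T|\le Kn$. With probability at least $1-2n^{-r/6}$, every $U$ with $|U|\le n/K^2$ has $e(U)\le r|U|/2$.
\end{lemma}
\begin{proof}
Let $\rho=r/2\ge6$ and $1\le u\le n/K^2$, so that $K\le\sqrt{n/u}$. For a fixed $U$ of size $u$, the variable $e(U)$ is binomial with mean at most $Ku^2/n$. The probability that some such $U$ has $e(U)\ge\rho u$ is at most
\[
\Bigl[\frac{en}{u}\Bigl(\frac{eKu}{\rho n}\Bigr)^{\rho}\Bigr]^u
\le\Bigl[e\Bigl(\frac e\rho\Bigr)^{\rho}\Bigl(\frac un\Bigr)^{\rho/2-1}\Bigr]^u
\le\Bigl(\frac un\Bigr)^{\rho u/3}.
\]
In this range, the ratio of consecutive bounds is at most $(e(u+1)/n)^{\rho/3}\le1/2$. Their sum is therefore at most $2n^{-\rho/3}$.
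\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unplanned}]
We will find an event $\mathcal E$ of probability at least $1-n^{-K^{0.01}}$ such that $\Psi(T)\le M$ on $\mathcal E$ and $\E[\Phi(T)\mathbf 1_{\mathcal E}]\le n/(2K)$. This suffices, because $Mn^{-K^{0.01}}\le6Kn\cdot2^{-K^{0.01}}\le n/(2K)$.

\emph{Case 1: $\ln n\le K^{0.02}$.} Let $\mathcal E$ be the event that $P_v\le K$ for all $v$. By Lemma~\ref{lem:margin}, it fails with probability at most $n\exp(-\Omega(K^{0.04}))\le\exp(-K^{0.03})\le n^{-K^{0.01}}$. On $\mathcal E$, the plan rejects no firm bid and is therefore closed. So $\Phi(T)=0$ and $\Psi(T)\le|T|\le M$.

\emph{Case 2: $\ln n>K^{0.02}$.} Now $n$ is large, $K<(\ln n)^{50}$, and $H\ge2$. We have $\E[\deg(v)^2]=O(K^2)$ and $(P_v-K+r)^+\le\deg(v)\cdot\mathbf 1[P_v>K-r]$. By Cauchy--Schwarz and Lemma~\ref{lem:margin},
\[
\E[G]\le n\exp(-\Omega(K^{0.04}))\le n/K^8 .
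\]
Changing the hashes of one ball amounts to a deletion and an insertion, so it changes $G$ by at most $4$ by Lemma~\ref{lem:plan}. McDiarmid's inequality gives
\[
\Pr[4G>n/K^2]\le2\exp(-\Omega(n/K^5))\le e^{-\sqrt n}.
\]
Let $\mathcal E$ be the event that $4G\le n/K^2$ and that the conclusion of Lemma~\ref{lem:sparse} holds. It fails with probability at most $e^{-\sqrt n}+2n^{-r/6}\le n^{-K^{0.01}}$. On $\mathcal E$, Lemma~\ref{lem:repair} applies, so $\Psi(T)\le M$. Applying Cauchy--Schwarz to the sum over $Z$, and then to the expectation, gives
\[
\E[\Phi(T)\mathbf 1_{\mathcal E}]\le\Bigl(4\E[G]\sum_{v\in[n]}\E\bigl[(4\deg(v)+8K)^2\bigr]\Bigr)^{1/2}=O(n/K^3)\le\frac n{2K}.\qedhere
\]
\end{proof}

\subsection{The Recourse of Slice, Spread, and Drain}

To apply Lemma~\ref{lem:window}, we need monotonicity. This takes a short argument, because an insertion can slice an old ball and so remove one of its bids.

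\begin{lemma}\label{lem:monotone}
Slice, Spread, and Drain is monotone.
\end{lemma}
\begin{proof}
Let $T'=T\cup\{z\}$. If no ball of $T$ changes its opening level, then $B(T)\subseteq B(T')$ by minimality. Otherwise, exactly one ball $y\in T$ becomes sliced, and $z$ is an unsliced bulk ball that is higher than $y$ and has the same home. Form a set $C$ from $B(T')$ by deleting all bids of $z$ and adding $(y,0)$. Then $C$ contains the opening bids of $T$.

We claim that $C$ is closed. Let $\beta$ be a bid that is rejected in $C$. If $\beta=(y,0)$, then its successor is an opening bid of $T'$ and lies in $C$. Otherwise, take $K$ bids of $C$ that outrank $\beta$ at its bin. If $(y,0)$ is among them, replace it by the higher bid $(z,0)$. This shows that $\beta$ is rejected in $B(T')$, so its successor lies in $B(T')$ and hence in $C$.

It follows that $B(T)\subseteq C$, which gives $c_T(x)\le c_{T'}(x)$ for every $x\in T$.
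\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drain}]
Apply Lemma~\ref{lem:window} with $M=6Kn$ and $k=|S|$. By \eqref{eq:split} and $\Psi_0\le M$,
\[
\Psi_0\le\min(\Psi,M)\le\Psi_0+\min(\Phi,M).
\]
By Lemma~\ref{lem:plan}, adding $W$ balls increases $\Psi_0$ by at most $2W$. Proposition~\ref{prop:unplanned} now gives $f(k+W)-f(k)\le2W+n/K$. It also gives
\[
k\Pr[\Psi(T_{k+W})>M]\le Kn^{1-K^{0.01}}\le1/K .
\]
The expected recourse is thus at most $1+2+n/(KW)+1/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
Take $K=L=\lceil\mu+2\mu^{-1/5}\rceil$ and $W=\lceil\eps n\rceil$. Since $\eps\le\mu^{-1/5}$, every $S$ with $|S|\le m-1$ satisfies $|S|+W\le m+\eps n\le(K-\eps)n$. Proposition~\ref{prop:drain} bounds the expected recourse by $3+(1+K^{1/5})/K=3+O(\mu^{-4/5})$. The load bound follows from \eqref{eq:load} and Proposition~\ref{prop:unplanned}.
\end{proof}

\section{Tracking the Current Number of Balls}\label{sec:final}

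We now let the capacity follow $|S|/n$. The plan is to make the capacity change with probability $O(1/n)$ in any given operation, and to show that a change moves $O(n)$ balls in expectation.

\subsection{The Algorithm}

By Lemma~\ref{lem:density}(b), there is an absolute constant $\eta\in(0,1/4]$ such that $K-1+2\eta<\lambda_K^*$ for all $2\le K<K_0$. Let $W=\lceil\eta n\rceil$. In addition to $J$ and the dummy hashes, the tape supplies independent uniform values $\theta\in[1-\eta,1]$ and $\varphi\in[0,1)$. Given $S$, the algorithm does the following.
\begin{enumerate}
\item Set $K=\max\{2,\lceil|S|/n+\theta\rceil\}$.
\item If $K<K_0$, allocate $S$ using the plain auction with capacity $K$ and window $W$.
\item Otherwise, let $L$ be the smallest number of the form $2^{i+\varphi}$, $i\in\mathbb Z$, that is at least $K$. Allocate $S$ using Slice, Spread, and Drain with capacity $K$, scale $L$, and window $W$.
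\end{enumerate}
The same dummy balls are used for all capacities. The output depends only on $S$, the hashes, and the tape, so the algorithm is history independent. The choice of $K$ ensures that
\begin{equation}\label{eq:room}
|S|+W-1\le(K-1+2\eta)n .
\end{equation}
For $K\ge K_0$, the right side is at most $(K-K^{-0.2})n$. Write $\mathcal A^K_S$ for the allocation of $S$ that Steps 2 and 3 produce with a given capacity $K$.

\subsection{Bounding the Cost of a Capacity Change}

\begin{lemma}\label{lem:capacity}
Fix $S$ and $K\ge2$ satisfying \eqref{eq:room}. The expected number of balls on which $\mathcal A_S^K$ and $\mathcal A_S^{K+1}$ differ is $O(n)$.
\end{lemma}
\begin{proof}
If $K<K_0$, there are only $O(n)$ balls. So assume that $K\ge K_0$. The two scales differ only if some $2^{i+\varphi}$ lies in $[K,K+1)$, which has probability $\log_2(1+1/K)\le2/K$. Since $|S|\le Kn$, this event contributes at most $2n$.

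Fix a value of $\varphi$ for which the scales agree. The two auctions then have the same sinks, types, homes, and order, and their thresholds $\tau$ differ by at most one. So their sets of sliced balls differ in at most $n$ balls. It follows that the values $P_v$ of the regular bins differ by at most $2n$ in total, and that the values $q_v$ differ by at most $3n$ in total. The drained balls of a bin form an initial segment of the same list in both auctions. Hence the two planned allocations differ on at most $4n$ balls.

Finally, each output differs from its own planned allocation on at most $\min(\Phi(T),|S|)$ balls of $S$. This also holds when $\Phi(T)=\infty$. By Proposition~\ref{prop:unplanned}, each of these two quantities has expectation at most $n/K$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the recourse. Let $S'=S\cup\{z\}$. Condition on $\theta$, which determines the capacities $K$ of $S$ and $K'\in\{K,K+1\}$ of $S'$. We pass from $\mathcal A_S^K$ to $\mathcal A_S^{K'}$, and then to $\mathcal A_{S'}^{K'}$.

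The first step moves no balls unless $K'\ne K$. That requires an integer in $[|S|/n+\theta,(|S|+1)/n+\theta)$, which has probability at most $1/(\eta n)$ over $\theta$. By Lemma~\ref{lem:capacity}, the first step contributes $O(1)$ to the expected recourse.

For the second step, \eqref{eq:room} applied to $S'$ gives $|S|+W\le(K'-1+2\eta)n$, and we have $n/W\le1/\eta$. If $K'\ge K_0$, the expected recourse is $O(1)$ by Proposition~\ref{prop:drain}. For each of the finitely many smaller values of $K'$, it is $O(1)$ by Proposition~\ref{prop:plain}.

We now bound the load, assuming that $S$ is nonempty. Then $K\le\lceil|S|/n\rceil+1$, so \eqref{eq:load} gives the first load bound. For the second, fix $c\ge1$ and let $Q=\lceil|S|/n\rceil+c$. It suffices to show that $\Pr[\OPT(S)>Q]=O(n^{-c})$. Note that $Q\ge c+1$ and $|S|\le(Q-1)n$. If $Q\ge\max(K_0,c^{100})$, then Proposition~\ref{prop:unplanned} bounds the probability by $n^{-c}$. For each of the finitely many other values of $Q$, Lemma~\ref{lem:density} and Hall's theorem bound it by $O(n^{1-Q})=O(n^{-c})$.
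\end{proof}

\section{Open Questions}

Theorem~\ref{thm:main} determines the expected recourse of two-choice load balancing up to a constant factor. For constant overload and large $\mu$ and $n$, Theorem~\ref{thm:heavy} and Proposition~\ref{prop:lower} leave a gap between $2$ and $3$ in the leading constant. It would be interesting to close it.

Theorem~\ref{thm:heavy} leaves about $K^{-1/5}$ free slots per bin, while Theorem~\ref{thm:threshold} approaches the static threshold with a constant that depends on the distance to it. What is the best recourse as a function of $K$ and the amount of free space?

Finally, our results count moves. The question raised in \cite{BKSS} of implementing bucketized cuckoo hashing with constant expected update \emph{time} and little metadata is not answered here.

\appendix

\section{Subgraph Densities Below the Threshold}\label{app:density}

We prove Lemma~\ref{lem:density}. Here $K\ge2$ is fixed, implicit constants may depend on $K$ and $\lambda$, and we may assume that $n$ is large.

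\paragraph{Small sets.} Let $\kappa=K-1/4$, and consider at most $Kn$ balls. We claim that there is an $\alpha=\alpha(K)\in(0,1/4]$ such that, with probability $1-O(n^{1-K})$,
\begin{equation}\label{eq:small}
e(U)\le\kappa|U|\qquad\text{whenever }|U|\le\alpha n .
\end{equation}
A violation with $|U|=1$ requires $K$ balls whose choices all equal the same bin. This has probability at most $n(Kn)^Kn^{-2K}=O(n^{1-K})$. A violation with $|U|=u\ge2$ has probability at most
\[
\Bigl(\frac{en}u\Bigr)^u\Bigl(\frac{eKu}{\kappa n}\Bigr)^{\kappa u}=\Bigl(C\Bigl(\frac un\Bigr)^{\kappa-1}\Bigr)^u,\qquad C=e(eK/\kappa)^\kappa .
\]
The ratio of consecutive bounds is at most $C(e(u+1)/n)^{\kappa-1}$. For small enough $\alpha$, this is at most $1/2$ whenever $u+1\le\alpha n$. The sum over $2\le u\le\alpha n$ is then $O(n^{-2(\kappa-1)})=O(n^{1-K})$.

\begin{proof}[Proof of Lemma~\ref{lem:density}(a)]
Adding balls only increases $e(U)$, so assume that there are exactly $\lfloor\lambda n\rfloor$ balls. Choose $\lambda'>\lambda$ such that $\lfloor\lambda'n\rfloor$ balls have $\OPT\le K$ with probability $1-o(1)$. Let
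\[
\beta=(\lambda'-\lambda)\alpha^2/4,\qquad Y=\max_{|U|>\alpha n}\bigl(e(U)-K|U|\bigr).
\]
Add $\lfloor\lambda'n\rfloor-\lfloor\lambda n\rfloor$ fresh balls. The number that fall inside a maximizing set $U$ is binomial with mean at least $4\beta n-1$, so it exceeds $3\beta n$ with probability $1-o(1)$. If this happens and $Y\ge-3\beta n$, then the enlarged set has $\OPT>K$. Hence $\Pr[Y\ge-3\beta n]=o(1)$.

Changing the hashes of one ball changes $Y$ by at most one. By McDiarmid's inequality, $|Y-\E Y|\le\beta n$ with probability $1-e^{-\Omega(n)}$. It follows that $\E Y\le-2\beta n$, and then that $Y\le-\beta n$ with probability $1-e^{-\Omega(n)}$. In that case, $e(U)\le(K-\beta)|U|$ whenever $|U|>\alpha n$. Together with \eqref{eq:small}, this proves the claim with $\gamma=\min(\beta,1/4)/K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:density}(b)]
Consider exactly $\lambda n$ balls, where $K-1\le\lambda\le K-1/2$. A set $U$ of size $xn$ can have $e(U)>K|U|$ only if $x\le\lambda/K$. Put $y=1-x$ and $q=Kx/\lambda\in[x,1]$. By the entropy bound on $\binom n{xn}$ and a Chernoff bound, such a set exists with probability at most $e^{-nF(\lambda,x)}$, where
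\[
F(\lambda,x)=\lambda\KL(q\,\|\,x^2)-x\ln(1/x)-y\ln(1/y).
\]
We show that $F(\lambda,x)>0$ when $\lambda=K-1$ and $0<x\le\lambda/K$. In this case $q-x=x/\lambda$, $\lambda q=(\lambda+1)x$, and $\lambda(1-q)=(\lambda+1)y-1\ge0$. We use the identity
\[
\KL(q\,\|\,x^2)=\KL(q\,\|\,x)+q\ln(1/x)-(1-q)\ln(1+x),
\]
together with $\KL(q\,\|\,x)\ge2(q-x)^2$, $\ln(1+x)\le x$, and $y\ln(1/y)\le x$. These give
\[
F(\lambda,x)/x\ \ge\ 2x/\lambda+\lambda\bigl(\ln(1/x)-y\bigr)-y .
\]
The right side is positive in each of three cases.
\begin{itemize}
\item If $x>1/4$, use $\ln(1/x)-y\ge y^2/2$ and $2x/\lambda+\lambda y^2/2\ge2y\sqrt x>y$.
\item If $x\le1/4$ and $\lambda\ge2$, then $\lambda(\ln(1/x)-y)\ge2(\ln4-3/4)>1>y$.
\item If $x\le1/4$ and $\lambda=1$, the right side equals $\ln(1/x)+4x-2\ge\ln4-1>0$.
\end{itemize}
The function $F$ is continuous on the compact region $K-1\le\lambda\le K-1/2$, $\alpha\le x\le\lambda/K$. So there is a $\zeta\in(0,1/2)$ such that $F\ge\zeta$ on the part of this region where $\lambda\le K-1+\zeta$. For $\lfloor(K-1+\zeta)n\rfloor$ balls, the probability that some $U$ with $|U|>\alpha n$ has $e(U)>K|U|$ is thus at most $ne^{-\zeta n}$. By \eqref{eq:small} and Hall's theorem, $\lambda_K^*\ge K-1+\zeta$.
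\end{proof}

\section{A Lower Bound on the Leading Constant}\label{app:lower}

\begin{prop}\label{prop:lower}
Consider a history-independent algorithm whose allocation of a set depends on $h_1,h_2$ only through their values on that set. Fix a set $S$ of $m=\mu n$ balls, where $\mu\ge2$. Let $\ell_v$ be the load of bin $v$ in the allocation of $S$, and suppose that $\E\sum_v(\ell_v-\mu)^+\le gn$. Then the expected recourse is at least
\[
2-O\Bigl(\frac1n+\frac1\mu+g\sqrt{\frac{\log\mu}{\mu}}\Bigr).
\]
\end{prop}

The algorithm of Theorem~\ref{thm:heavy} satisfies these assumptions with $g=O(1)$.

\begin{proof}
For $x\in S$, let $\ell^x_v$ denote the loads for $S\setminus\{x\}$, let $Q_x$ be the number of other balls that move when $x$ is inserted, and let $I_x=\mathbf 1[h_1(x)\ne h_2(x)]$. When $I_x=1$, the insertion raises the combined load of the two choices of $x$ by at least $1-Q_x$. So
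\begin{equation}\label{eq:moves}
Q_x\ge I_x-\sum_{i=1}^2I_x\bigl(\ell_{h_i(x)}-\ell^x_{h_i(x)}\bigr).
\end{equation}
Fix $i$, and put $\nu=(1-1/n)\mu$. The hashes of $x$ are independent of $\ell^x$, so
\[
\E[I_x\ell^x_{h_i(x)}]=(1-1/n)(m-1)/n\ge\nu-1/n .
\]
Let $a_v$ count the balls $x\in S$ with $I_x=1$ and $h_i(x)=v$. It is binomial with mean $\nu$. Since $\sum_v(\ell_v-\mu)=0$,
\[
\sum_{x\in S}\E[I_x\ell_{h_i(x)}]=\E\sum_va_v\ell_v=m\nu+\E\sum_v(a_v-\nu)(\ell_v-\mu).
\]
Choose $t=O(\sqrt{\mu\log\mu})$ so that $\Pr[|a_v-\nu|>t]\le\mu^{-4}$. The terms with $|a_v-\nu|\le t$ contribute at most $t\,\E\sum_v|\ell_v-\mu|\le2tgn$ to the last expectation. Every term is at most $(\deg(v)+\mu)^2$, whose second moment is $O(\mu^4)$. By Cauchy--Schwarz, the other terms contribute $O(n)$. Averaging \eqref{eq:moves} over $x\in S$ now gives
\[
\frac1m\sum_{x\in S}\E[Q_x]\ge1-\frac3n-O\Bigl(\frac{tg+1}\mu\Bigr).
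\]
Some $x$ attains at least this average, and inserting it has recourse $1+Q_x$.
\end{proof}

\section{Concentration Inequalities}\label{app:conc}

\paragraph{Chernoff bounds.} Let $X\sim\Bin(N,p)$ have mean $\nu$. For $t,a>0$ and $p\le q\le1$,
\[
\Pr[|X-\nu|\ge t]\le2e^{-t^2/(2\nu+2t)},\qquad
\Pr[X\ge a]\le(e\nu/a)^a,\qquad
\Pr[X\ge qN]\le e^{-N\KL(q\|p)} .
\]
Here $\KL(q\,\|\,p)=q\ln\frac qp+(1-q)\ln\frac{1-q}{1-p}$. Pinsker's inequality states that $\KL(q\,\|\,p)\ge2(q-p)^2$.

\paragraph{McDiarmid's inequality \cite{McD}.} Let $F$ be a function of $N$ independent random variables, and suppose that altering one variable alters $F$ by at most $b$. Then, for $t>0$,
\[
\Pr[|F-\E F|\ge t]\le2e^{-2t^2/(Nb^2)} .
\]

\end{document}
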